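# An Isolated Triplet Branch at Arbitrary Interdimer Coupling in Unfrustrated Spin Gap Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lowest magnetic excitation of a gapped, unfrustrated $S=1/2$ Heisenberg magnet is studied in arbitrary dimension, without expanding in the interdimer exchange. It is proved to be a single triplet branch, separated near its minimum from all other magnetic states of the same wave vector. The branch has nonzero spectral weight, an analytic dispersion and a finite, positive effective mass. Its weight at the minimum is bounded below explicitly by equal-time spin correlations. Thus, in the absence of frustration, the sharp mode survives the failure of the weakly coupled dimer approximation for as long as the gap stays open. The application to TlCuCl$_3$ is discussed.

Neutron data on coupled dimers, ladders and alternating chains are normally interpreted in terms of one sharp triplet branch with a parabolic minimum. A gap above a singlet ground state does not by itself guarantee such a branch. The magnetic spectrum could begin with a continuum, as it does in a band insulator.

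TlCuCl$_3$ raises this question directly. Oosawa *et al.* [1] observed a dispersive magnetic mode with its minimum at ${\bf Q}=(1,0,1)$ and fitted it to the formula for weakly coupled dimers. One fitted coupling was too large for that description to be justified. Later analyses used a sixth-order series [2] and bond operators [3], and in Ref. [2] the largest interdimer exchange is $0.45$ of the intradimer one. These methods start from a sharp triplet. So does the theory of field-induced condensation [4], where the curvature of the branch gives the magnon mass.

In two and three dimensions, rigorous constructions of an isolated branch have, to our knowledge, required sufficiently weak perturbations of decoupled units [5,6]. Beyond that regime, isolation has been taken as a hypothesis [7,8]. Here we remove the weak-coupling condition for unfrustrated Heisenberg magnets.

Consider ${\cal H}=\sum_{\langle x,y\rangle}J_{xy}{\bf S}_x\cdot{\bf S}_y$ on a torus of $L^d$ cells, with $\nu$ spins per cell and $N=\nu L^d$. The couplings are periodic and of finite range, and the bonds connect the infinite lattice. We assume:

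**(A)** There are cell-periodic signs $\varepsilon_x=\pm1$ with $\varepsilon_x\varepsilon_yJ_{xy}\le0$ on every bond.

**(B)** Along a sequence $L\to\infty$, the ground state $\psi$ is nondegenerate, and all other levels lie at least $\gamma>0$ above it, with $\gamma$ independent of $L$.

Thus $\psi$ is a singlet. Let $E_0$ and $E_1$ be the lowest energies with $S^z=0$ and $S^z=1$, and put $\Delta=E_1-E_0$. The *weight* of a state is its squared overlap with
$$\psi_{\bf q}=N^{-1/2}\sum_x\varepsilon_xe^{i{\bf q}\cdot{\bf r}_x}S_x^+\psi ,$$
where ${\bf r}_x$ labels the cell of $x$. The point ${\bf q}=0$ corresponds to the Néel pattern $\varepsilon_x$.

**Theorem 1.** The lowest $S^z=1$ state has weight
$$Z(0)\ge\nu^{-2}\kappa^{-4},\qquad \kappa=\max_w\sum_v\big|2\langle S^z_vS^z_w\rangle\big|^{1/4}.\tag{1}$$
The factor $\nu^{-2}$ can be omitted if all sites are equivalent by symmetry. The number $\kappa$ is bounded uniformly in $L$, so $Z(0)\ge Z_0>0$.

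**Theorem 2.** There are $\delta,q_0>0$, independent of $L$, such that the following hold in the sector $S^z=1$ for large $L$.

(a) For each ${\bf q}$ there is at most one state with excitation energy $\le\Delta+\delta$.

(b) For $|{\bf q}|\le q_0$ this state exists and belongs to a triplet. Its excitation energy is $\omega({\bf q})\le\Delta+\delta/2$ and its weight is $Z({\bf q})\ge Z_0/2$.

(c) For each $q_1>0$ there is $\delta_1>0$ such that, for large $L$, no state with $|{\bf q}|\ge q_1$ lies below $\Delta+\delta_1$.

(d) Every sequence of sizes has a subsequence along which $\Delta$, $\omega$ and $Z$ converge. The limits are analytic near ${\bf q}=0$, and
$$\omega({\bf q})=\Delta+\tfrac12{\bf q}\cdot{\sf M}^{-1}{\bf q}+O(q^4),\qquad{\sf M}^{-1}\text{ positive definite}.\tag{2}$$

The proof rests on the quantum Lee–Yang property of Asano and of Suzuki and Fisher [9]. That property has recently been applied to ground states and to field-induced gaps [10]. We use it to bound excited states pointwise by the ground state, through an exchange inequality of the kind found by Anari *et al.* [11]. Combining uniform integrability with a weak Poincaré inequality, as we then do, is a known route to spectral gaps of Markov operators [12].

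We first fix the notation. Constants $C,c>0$ depend only on the lattice, the couplings and $\gamma$. Rotate the spins with $\varepsilon_x=-1$ by $\pi$ about $z$, and let $b_x^\dagger$ be the raising operator in this frame. Basis states are labelled by their sets of up spins, written $X$ for $S^z=0$ and $U$ for $S^z=1$. We write $X+v$ and $U-v$ for adding and removing a site. The transposition of the ends of a bond $e$ is $\sigma_e$, and $U^e=\sigma_eU$.

The nonzero off-diagonal elements of ${\cal H}$ are now $-j_e=-|J_e|/2$. By the Perron–Frobenius argument [13], $\psi$ and the lowest $S^z=1$ state $T$ are nondegenerate, positive and translation invariant. Both are normalized. In the sector $S^z=i$, the operator $K_i=K_i(t)=e^{-t({\cal H}-E_i)}$ has norm one, and positive entries for $t>0$. Define
$$h_v=b_v^\dagger\psi,\qquad m_v=\langle h_v,T\rangle,\qquad G_{uv}(t)=\langle h_u,K_1(t)h_v\rangle .$$
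Then $h_v(U)=\psi(U-v)$ for $v\in U$, and $h_v(U)=0$ otherwise. Rotational invariance gives $G_{uv}(0)=|2\langle S^z_uS^z_v\rangle|$ and $\|h_v\|^2=1/2$. Also $\langle h_v,({\cal H}-E_0)h_v\rangle=\langle h_v,[{\cal H},b_v^\dagger]\psi\rangle\le C$, so $\Delta\le C$.

The clustering theorem [14] gives $|\langle\psi,b_ue^{-t({\cal H}-E_0)}b_v^\dagger\psi\rangle|\le Ce^{-c|u-v|}$ for $0\le\gamma t\le2c|u-v|$. Hence, for all $t\ge0$,
$$0\le G_{uv}(t)\le\min\{1,\,Ce^{Ct-c|u-v|}\}.\tag{3}$$
In particular $\kappa\le C$.

Next we identify a vector $f$ with the polynomial $\sum_Af(A)\prod_{x\in A}z_x$. A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. Differentiation, setting a variable to zero, positive rescaling and limits preserve stability, provided the result is nonzero. We use two further facts.

- A linear operator on polynomials of degree at most one in each variable preserves stability if its symbol, the image of $\prod_x(z_x+z'_x)$, is stable [15].
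- A quadratic form with nonnegative coefficients and exactly one positive eigenvalue is stable [16].

The imaginary-time evolution of one bond is proportional to $1+\theta\sigma_e$ if the bond is ferromagnetic. If it is antiferromagnetic, it is proportional to $1+\theta P$, where $P$ projects on $z_x+z_y$. Here $\theta\ge0$. The symbol is
$$a_1(z_xz_y+z'_xz'_y)+a_2(z_xz'_y+z_yz'_x)+a_3(z_xz'_x+z_yz'_y),$$
with $(a_1,a_2,a_3)=(1+\theta,1,\theta)$ or $(1,1+\theta/2,\theta/2)$, respectively. Its eigenvalues are proportional to $a_1+a_2+a_3$ and to the three numbers $a_i-a_j-a_k\le0$. By the Trotter formula, $e^{-t{\cal H}}$ therefore preserves stability, also in the presence of a spectator variable $z_0$.

Call $(f,g)$ a *stable pair* if $f+z_0g$ is stable. Three such pairs are
$$(K_1\delta_U,\,K_0\delta_{U-w}),\qquad(T,\psi),\qquad(K_1h_v,\psi),\tag{4}$$
where $\delta_U$ is a basis vector and $w\in U$. The first arises by evolving $(z_w+z_0)\prod_{x\in U-w}z_x$. The second is its limit $t\to\infty$, up to positive factors, and it shows that $\psi$ is stable. For the third, $h_v+z_0\psi$ equals $(z_v+z_0)$ times $\psi$ with $z_v$ replaced by $(z_v^{-1}+z_0^{-1})^{-1}$, which lies in the upper half-plane.

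**Lemma 1.** If $(f,g)$ is a stable pair of positive vectors in the sectors $S^z=1$ and $0$, then
$$\sqrt{f(U)\langle\psi,g\rangle}\le\sum_{v\in U}\sqrt{g(U-v)\langle h_v,f\rangle}.\tag{5}$$

*Proof.* Fix $U$ and $X$. Differentiate in the variables of $U\cap X$ and set those outside $U\cup X$ to zero. Put $z_v=c_v\zeta$ on $U\setminus X$, with $c_v>0$, and $z_x=-1/\zeta$ on $X\setminus U$. By stability, the ratio of the resulting $f$ and $g$ is a real rational function of $\zeta$ with nonnegative imaginary part in the upper half-plane.

Such a function has the form $a\zeta+a'+\sum_ka_k/(\zeta_k-\zeta)$ with $a,a_k\ge0$ and real $\zeta_k$. Its slope at $0$ is therefore at least its slope at infinity. With sums over $v\in U\setminus X$, this reads
$$\frac{\sum_vc_vf(X+v)}{g(X)}\ge\frac{f(U)}{\sum_vg(U-v)/c_v}.$$
Choosing $c_v^2=g(U-v)/f(X+v)$ gives
$$\sqrt{f(U)g(X)}\le\sum_v\sqrt{f(X+v)g(U-v)}.$$
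Multiply by $\sqrt{\psi(X)}$, take the $\ell^2$ norm in $X$, and use the triangle inequality. ∎

Write $\varphi_v=K_1h_v$. For the three pairs (4), Lemma 1 gives
$$K_1(U,U')\le\frac1{h_w(U)}\Big[\sum_{v\in U'}\sqrt{K_0(U-w,U'-v)\,\varphi_v(U)}\Big]^2,\tag{6}$$
$$\sqrt{T(U)}\le\sum_v\sqrt{m_vh_v(U)},\qquad\sqrt{\varphi_v(U)}\le\sum_u\sqrt{G_{uv}(t)h_u(U)}.\tag{7}$$

*Proof of Theorem 1.* Let $\Omega_w$ be the set of $U$ for which $h_w(U)=\max_vh_v(U)$, and let $\bar m=\max_vm_v$. On $\Omega_w$ we have $h_v^2\le h_vh_w$. Equation (7) and Minkowski's inequality give
$$1=\|T\|^2\le\bar m^2\sum_w\sum_{U\in\Omega_w}\Big(\sum_vh_v^{1/2}\Big)^4\le\bar m^2\sum_w\Big(\sum_vG_{vw}(0)^{1/4}\Big)^4\le N\bar m^2\kappa^4.\tag{8}$$
Now $Z(0)=N^{-1}(\sum_vm_v)^2$ and all $m_v$ are positive. At least $N/\nu$ of them equal $\bar m$, and all do if the sites are equivalent. ∎

We turn to the isolation of this state. Introduce
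$$W(U)=\Big[N^{-1}\sum_vh_v(U)^2\Big]^{1/2},\qquad\lambda(A)=\sum_{U\in A}W(U)^2,\qquad\mu(X)=\psi(X)^2.$$
The total mass of $\lambda$ is $1/2$. For a translation-invariant set $A$,
$$\lambda(A)=\nu^{-1}\sum_{y\in\text{cell }0}\mu\{X\not\ni y:\ X+y\in A\}.\tag{9}$$
The next lemma says that a low-energy state cannot concentrate on a set of small $\lambda$.

**Lemma 2.** Let $\chi$ be a unit vector with $S^z=1$, a definite wave vector, and spectral support in $[E_1,E_1+\gamma/4]$. Then $\sum_{U\in A}|\chi(U)|^2\le C\lambda(A)^{1/4}$ for every set $A$.

*Proof.* Put $s=d+1$ and $\langle x\rangle=1+|x|$. On $\Omega_w$ define
$$R_w=\sum_u\langle u-w\rangle^s(h_u/h_w)^{1/2}.$$
There $W^2\le h_w^2R_w/N$. As in (8),
$$\sum_{\Omega_w}h_w^2R_w^{25}\le\Big(\sum_u\langle u-w\rangle^sG_{uw}(0)^{1/25}\Big)^{25}\le C.$$
So the translation-invariant set $D=\bigcup_w\{U\in\Omega_w:R_w>R\}$ has $\lambda(D)\le CR^{-24}$.

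By (3),
$$G_{uv}(t)^{1/2}\le C(1+t)^s\langle u-v\rangle^{-s}\le C(1+t)^s\langle u-w\rangle^s\langle v-w\rangle^{-s}.$$
Insert this in (7) and then in (6), and apply the Schwarz inequality. For $U\in\Omega_w\setminus D$ we obtain
$$K_1(U,U')\le C(1+t)^{2s}R^2\sum_{v\in U'}\langle v-w\rangle^{-s}K_0(U-w,U'-v).\tag{10}$$

Let $A$ be translation invariant, with $\lambda(A)=p>0$. Choose $t=\gamma^{-1}\log(1/p)$ and $R=p^{-1/12}$, and set
$$\xi_w=N^{-1/2}h_w1_{(A\setminus D)\cap\Omega_w}.$$
Then $W1_{A\setminus D}\le R^{1/2}\sum_w\xi_w$ and $\sum_w\xi_w^2\le W^21_A$. Translation invariance gives $\|\xi_w\|^2\le\nu p/N$. Moreover, for all $v$,
$$\langle\psi,b_v\xi_w\rangle=\langle h_v,\xi_w\rangle\le\langle h_w,\xi_w\rangle=\sqrt N\|\xi_w\|^2\le\nu p/\sqrt N.$$
By (B), $K_0$ differs from the projector on $\psi$ by at most $e^{-\gamma t}=p$ in norm. Thus $\langle b_v\xi_{w'},K_0b_w\xi_w\rangle\le Cp^2/N$, and (10) yields
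$$\langle\xi_{w'},K_1\xi_w\rangle\le C(1+t)^{2s}R^2p^2/N.$$

We use this for $|w-w'|\le\ell$. For the other pairs we use $\langle\xi_{w'},K_1\xi_w\rangle\le G_{ww'}(t)/N$. By (3), their sum is at most $Cp^2$ if $\ell$ is a large enough multiple of $1+t$. Since also $\lambda(D)\le Cp^2$,
$$\|K_1(t/2)W1_A\|^2\le C(1+t)^{2s+d}R^3p^2\le Cp^{3/2}.$$

Write $\chi=K_1(t/2)\chi'$, where $\|\chi'\|\le e^{\gamma t/8}=p^{-1/8}$. Positivity of the kernel gives $|\chi|\le K_1(t/2)|\chi'|$, so $\langle|\chi|,W1_A\rangle\le Cp^{5/8}$. Taking $A=\{|\chi|>\tau W\}$, which is translation invariant, we find
$$\lambda\{|\chi|>\tau W\}\le C\tau^{-8/3}.$$
For an arbitrary set $A$ it follows that $\sum_A|\chi|^2\le\tau^2\lambda(A)+C\tau^{-2/3}$. Choose $\tau=\lambda(A)^{-3/8}$. ∎

For a positive vector $h$ define
$${\cal E}_h(\Phi)=\tfrac12\sum_{U,e}j_e\,h(U)h(U^e)\,|\Phi(U)-\Phi(U^e)|^2,$$
and likewise in the sector $S^z=0$. If ${\cal H}h=Eh$, then ${\cal E}_h(\Phi)=\langle h\Phi,({\cal H}-E)h\Phi\rangle$. This identity has three consequences.

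First, (B) gives ${\rm Var}_\mu\Phi\le{\cal E}_\psi(\Phi)/\gamma$.

Second, the Schwarz inequality and the sign of the off-diagonal elements give $\langle W,{\cal H}W\rangle\le N^{-1}\sum_v\langle h_v,{\cal H}h_v\rangle$. Hence
$${\cal E}_T(W/T)\le C.\tag{11}$$

Third, $\sigma_e$ is a local unitary, so ${\cal E}_\psi(\sigma_e\psi/\psi)\le C$. Keeping only the bond $e$ gives $\sum_X\psi(X)^3/\psi(X^e)\le C$. For $0\le f\le2$, the Schwarz and Hölder inequalities then give
$$\mu(f)^2\le C\sum_X\psi(X)\psi(X^e)f(X)^2,\qquad\mu(f\circ\sigma_e)\le C\mu(f)^{1/3}.\tag{12}$$

Let $Y$ consist of the sites of cell $0$ and of its translates by the $d$ primitive vectors.

**Lemma 3.** For each $\eta>0$ there is $\eta'>0$ with the following property for large $L$. If $\Phi(U)$ has a definite wave vector, $|\Phi|\le1$ and ${\cal E}_W(\Phi)\le\eta'$, then there is a constant $\alpha$ such that
$$\sum_{X\not\ni y}\mu(X)|\Phi(X+y)-\alpha|^2\le\eta\qquad(y\in Y).$$

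*Proof.* Put $\Phi_y(X)=\Phi(X+y)$ for $y\notin X$, and $\Phi_y(X)=0$ otherwise. Define
$$d(y,e)=\sum_X\psi(X)\psi(X^e)\,|\Phi_y(X)-\Phi_{\sigma_ey}(X^e)|^2.$$
We have $\sum_yh_y(U)h_{\sigma_ey}(U^e)\le NW(U)W(U^e)$. Together with translation invariance, this gives $\sum_ej_ed(y,e)\le2\nu\eta'$ for each $y$.

Fix a box $B\supset Y$ with $k$ sites. For $y,y'\in B$, write the transposition $\pi=(y\,y')$ as a product of a bounded number of $\sigma_e$. Telescoping and (12) show that $\Phi_y-\Phi_{y'}\circ\pi\to0$ in $L^2(\mu)$ as $\eta'\to0$, uniformly in $\Phi$ and large $L$. If $y,y'\notin X$, then $\pi X=X$. Hence
$$(\Phi_y-\Phi_{y'})1_{y,y'\notin X}\to0\quad\text{in }L^2(\mu).\tag{13}$$

Let $\tilde\Phi=(2/k)\sum_{y\in B}\Phi_y$. The difference $\tilde\Phi(X)-\tilde\Phi(X^e)$ equals $(2/k)\sum_{y\in B}[\Phi_y(X)-\Phi_{\sigma_ey}(X^e)]$, except on the at most $Ck$ bonds leaving $B$. On those bonds there is an extra term of modulus at most $4/k$. Therefore
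$${\rm Var}_\mu\tilde\Phi\le{\cal E}_\psi(\tilde\Phi)/\gamma\le C(\eta'+1/k).$$
The same estimate for the constant function $1$ shows that $\tilde1$, whose mean is one, has variance at most $C/k$.

By (13), $(\tilde\Phi-\tilde1\,\Phi_y)1_{y\notin X}\to0$. With $\alpha=\mu(\tilde\Phi)$, the sum in the lemma is thus at most $C/k+o(1)$. Choose $k$ large and then $\eta'$ small. ∎

**Lemma 4.** For each $\eta>0$ there is $\delta>0$ with the following property for large $L$. Let $\chi$ be a unit vector with $S^z=1$, a definite wave vector, and spectral support in $[E_1,E_1+\delta]$. Then, for some $\alpha$ with $|\alpha|\ge1/2$,
$$\sqrt N\,|\langle h_y,\chi-\alpha T\rangle|\le\eta\qquad(y\in Y).\tag{14}$$

*Proof.* Take $\delta\le\gamma/4$ and put $u=W/T$. Let $\rho_\Lambda(u)$ equal $1$ for $u\le\Lambda$ and $0$ for $u\ge\Lambda^2$, and be linear in $\log u$ in between. Since $uu'(\log u-\log u')^2\le(u-u')^2$, Eq. (11) gives
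$${\cal E}_W(\rho_\Lambda(u))\le C/\log^2\Lambda.$$
By Lemma 3 and (9), $\rho_\Lambda(u)$ is close to a constant in $L^2(\lambda)$ for large $\Lambda$ and $L$.

Now $\sum_{u>2}T^2\le\|W\|^2/4=1/8$. Lemma 2, applied to $T$, therefore gives $\lambda\{u\le2\}\ge c$. As $\rho_\Lambda=1$ on this set, the constant must be close to one. Consequently, for every small $\beta>0$ there is $\Lambda_1$ with $\lambda\{u>\Lambda_1\}\le\beta$ for large $L$.

Let $F=\chi/T$, so that ${\cal E}_T(F)\le\delta$. Set $M=\Lambda_1/\sqrt\beta$ and, for $\Lambda\ge\Lambda_1$,
$$\Phi=\rho_\Lambda(u)\,F\min\{1,M/|F|\}.$$
Then $\Phi=F$ outside the set $\{u>\Lambda_1\}\cup\{|\chi|>W/\sqrt\beta\}$, whose $\lambda$-measure is at most $2\beta$. The radial truncation is 1-Lipschitz, and $W\le\Lambda^2T$ wherever $\rho_\Lambda>0$. Hence
$${\cal E}_W(\Phi)\le CM^2/\log^2\Lambda+2\Lambda^4\delta.$$
Choose $\Lambda$ large and then $\delta$ small, and apply Lemma 3 to $\Phi/M$. We obtain $\alpha$ such that the sets
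$${\cal B}_y=\{X\not\ni y:\ |F(X+y)-\alpha|>\beta\},\qquad y\in Y,$$
have $\mu({\cal B}_y)\le C\beta$.

By (9), $\big||F|-|\alpha|\big|\le\beta$ outside a set of $\lambda$-measure at most $C\beta$. By Lemma 2, that set carries at most $C\beta^{1/4}$ of the squared norm of $\chi$ or of $T$. Both are unit vectors, so $|\alpha|=1+O(\beta^{1/4})$.

It remains to pass to overlaps. For a vector $\phi$ with translation-invariant modulus and a collection ${\cal B}$ of sets $X\not\ni y$,
$$\sum_{X\in{\cal B}}\psi(X)|\phi(X+y)|\le CN^{-1/2}\mu({\cal B})^{1/4}\|\phi\|.\tag{15}$$
To see this, let $f_{\bf n}$ be the translate of $h_y1_{U-y\in{\cal B}}$ by the lattice vector ${\bf n}$. The left side equals $(\nu/N)\langle\sum_{\bf n}f_{\bf n},|\phi|\rangle$. Also
$$\langle f_0,f_{\bf n}\rangle\le\min\{\mu({\cal B}),G_{y,y+{\bf n}}(0)\}\le\sqrt{\mu({\cal B})G_{y,y+{\bf n}}(0)},$$
so (15) follows from (3) and the Schwarz inequality.

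In particular $m_y\le CN^{-1/2}$. The complement of ${\cal B}_y$ contributes at most $\beta m_y$ to $|\langle h_y,\chi-\alpha T\rangle|$. By (15), ${\cal B}_y$ contributes at most $CN^{-1/2}\beta^{1/4}$. Taking $\beta$ small proves (14). ∎

*Proof of Theorem 2.* Choose $y$ in cell $0$ with $m_y=\bar m$. By (8), $\sqrt Nm_y\ge\kappa^{-2}\ge c$. For small fixed $\eta$, Lemma 4 shows that $\sqrt N|\langle h_y,\chi\rangle|\ge c/4$ for every unit vector in the spectral subspace of $[E_1,E_1+\delta]$ at wave vector ${\bf q}$. A linear functional that vanishes on no nonzero vector forces the dimension to be at most one. This proves (a).

Translating $y$ by the $i$th primitive vector leaves $m_y$ unchanged and multiplies $\langle h_y,\chi\rangle$ by $e^{iq_i}$. So (14) implies $|e^{iq_i}-1|\le C\eta$ for every $i$. Since $\eta$ is arbitrary, (c) follows.

For (b), consider
$$g_t({\bf q})=\langle\psi_{\bf q},K_1(t)\psi_{\bf q}\rangle=N^{-1}\sum_{u,v}e^{i{\bf q}\cdot({\bf r}_v-{\bf r}_u)}G_{uv}(t).$$
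Theorem 1 gives $g_t(0)\ge Z_0$. By (3), states above $\Delta+\delta/2$ contribute at most $Ce^{-\delta t/2}$. Fix $t$ so that this is below $Z_0/4$. Again by (3), there is $q_0$ such that $|g_t({\bf q})-g_t(0)|\le Z_0/4$ for $|{\bf q}|\le q_0$.

Weight at least $Z_0/2$ then lies at or below $\Delta+\delta/2$, and by (a) it belongs to one state. That state is an eigenstate of the total spin and overlaps the spin-one vector $\psi_{\bf q}$. It therefore belongs to a triplet.

For (d), pass to a subsequence along which $\Delta$ and all $G_{uv}(t)$ with integer $t$ converge. By (3), the limiting $g_t$ are analytic and bounded by $Ce^{Ct}$ in a fixed complex strip. For real $|{\bf q}|<q_0$, parts (a) and (b) give
$$g_t({\bf q})=Z({\bf q})e^{-t[\omega({\bf q})-\Delta]}+O(e^{-\delta t}),\tag{16}$$
where $Z$ and $\omega$ are any limit points of the finite-size values. Equation (16) determines them uniquely, so they converge.

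The function $D_t=g_tg_{t+2}-g_{t+1}^2$ is $O(e^{-\delta t})$ for these real ${\bf q}$ and $O(e^{Ct})$ in the strip. Apply the two-constants theorem to each variable in turn. It gives $|D_t|\le Ce^{-\delta t/2}$ in a complex neighborhood of $0$ that does not depend on $t$.

Put $x_t=g_{t+1}/g_t$ and $\vartheta=1-e^{-\delta/8}$. Choose $t_0$ large, and shrink the neighborhood so that $|g_{t_0}|\ge Z_0/2$ and $|x_{t_0}-1|\le\vartheta/2$ on it. We have $x_{t+1}-x_t=D_t/(g_tg_{t+1})$. Induction on $t\ge t_0$ then gives
$$|x_t-1|\le\vartheta,\qquad|g_t|\ge\tfrac12Z_0e^{-\delta(t-t_0)/8},\qquad|x_{t+1}-x_t|\le Ce^{-\delta t/4},$$
because the sum of the last bound over $t\ge t_0$ is less than $\vartheta/2$. Thus $x_t$ converges uniformly and exponentially fast to an analytic function $x_\infty$. Likewise $g_t/x_\infty^t$ converges uniformly to a nonvanishing analytic function. By (16), these limits are $e^{-(\omega-\Delta)}$ and $Z$.

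Finally, $G_{uv}=G_{vu}\ge0$, so $g_t({\bf q})/g_t(0)$ is the characteristic function of a symmetric probability distribution. Hence $\omega$ is even. The variance of this distribution along a unit vector ${\bf e}$ is $t\,\partial_{\bf e}^2\omega(0)+O(1)$, so $\partial_{\bf e}^2\omega(0)\ge0$.

If this derivative vanished, the variance would be bounded. Then $g_t(q{\bf e})\ge(1-Cq^2)g_t(0)$ for all $t$, which forces $\omega(q{\bf e})=\Delta$ for small $q$. That contradicts (c), and (2) follows. ∎

We now discuss the consequences for real and model magnets. The theorems hold wherever (A) and (B) do, however large the interdimer exchange and however small the gap. They are unconditional whenever a gap has been proved. One example is the square-lattice bilayer with $0<J_\parallel/J_\perp\le1/10$ [17].

Table I lists the exchange constants of TlCuCl$_3$ obtained in Ref. [2]. Assign the signs $(+,-)$ to the corner dimers and $(-,+)$ to the center dimers. Five of the six paths, including the large $J'_{(201)}$, then satisfy (A), and they connect the lattice in three dimensions. The exception is the weakest path, $J_{(100)}$. Setting it to zero and $J'_{(100)}$ to $1.02$ meV removes the frustration while preserving the effective coupling $J_{(100)}-J'_{(100)}/2$.

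The theorems apply to this five-path network throughout its gapped phase. All Cu sites are equivalent, so $Z(0)\ge\kappa^{-4}$ and all $m_v$ are equal. At a reciprocal lattice vector ${\bf Q}$, the intensity of the lowest mode is therefore proportional to
$$Z(0)\,\Big|\tfrac14\sum_{x\in\text{cell}}\varepsilon_xe^{i{\bf Q}\cdot{\bf x}}\Big|^2.$$
In the $a^*$–$c^*$ plane this selects odd $l$, in agreement with the minimum observed at $(1,0,1)$ [1]. Equation (2) establishes, for this network, the magnon mass used in Ref. [4].

The result has definite limits. The gap is a hypothesis, the frustrating path $J_{(100)}$ is not covered, and the exchange constants are not refitted. We give no numerical value for $\delta$ or $q_0$, and make no claim about the branch far from its minimum, where decay may be possible.

To conclude, every gapped, unfrustrated, periodic $S=1/2$ Heisenberg magnet has an isolated triplet branch at the bottom of its magnetic spectrum. The branch has a unique quadratic minimum and a spectral weight obeying (1). Strong interdimer exchange can invalidate the weak-coupling dispersion formula, but without frustration it cannot destroy this mode while the gap remains open.

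---

[1] A. Oosawa *et al.*, arXiv:cond-mat/0004108.

[2] A. Oosawa, T. Kato, H. Tanaka, K. Kakurai, M. Müller and H.-J. Mikeska, Phys. Rev. B **65**, 094426 (2002).

[3] M. Matsumoto, B. Normand, T. M. Rice and M. Sigrist, Phys. Rev. B **69**, 054423 (2004).

[4] T. Nikuni, M. Oshikawa, A. Oosawa and H. Tanaka, Phys. Rev. Lett. **84**, 5868 (2000).

[5] N. Datta and T. Kennedy, arXiv:cond-mat/0104199.

[6] D. A. Yarotsky, arXiv:math-ph/0411042.

[7] J. Haegeman *et al.*, Phys. Rev. Lett. **111**, 080401 (2013).

[8] S. Bachmann, W. Dybalski and P. Naaijkens, arXiv:1412.2970.

[9] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971).

[10] B. Wong, S. Bravyi, D. Gosset and Y. Liu, arXiv:2602.03605; C. Rayudu and J. Takahashi, arXiv:2607.10765; S. Bravyi, D. Gosset, Y. Liu and B. Wong, arXiv:2607.14401.

[11] N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant and T.-D. Vuong, arXiv:2004.07220.

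[12] F.-Y. Wang, arXiv:1305.4460, and references therein; L. Miclo, Invent. Math. **200**, 311 (2015).

[13] E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).

[14] B. Nachtergaele and R. Sims, Commun. Math. Phys. **265**, 119 (2006), Theorem 2.

[15] J. Borcea and P. Brändén, Invent. Math. **177**, 541 (2009).

[16] Y.-B. Choe, J. G. Oxley, A. D. Sokal and D. G. Wagner, Adv. Appl. Math. **32**, 88 (2004).

[17] T. Grover, arXiv:2611.07400.

**Table I.** Exchange constants of TlCuCl$_3$ from Ref. [2] and their compatibility with (A). Subscripts give the separation of the dimers, and a prime denotes inequivalent positions within the dimers.

| Path | Exchange (meV) | $\varepsilon_x\varepsilon_y$ | Satisfies (A) |
|---|---|---|---|
| $J$ (intradimer) | 5.68 | −1 | yes |
| $J'_{(201)}$ | 2.56 | −1 | yes |
| $J'_{(100)}$ | 1.70 | −1 | yes |
| $J_{(1\frac12\frac12)}$ | 0.91 | −1 | yes |
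| $J'_{(1\frac12\frac12)}$ | −0.57 | +1 | yes |
| $J_{(100)}$ | 0.34 | +1 | no |
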